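\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Generic entailments in arbitrary rank]{A local weight shifting operator and generic entailments in arbitrary rank}
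\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a weight shifting operator on every smooth mod $p$ representation of $\GL_4(\Q_p)$, and we bound its kernel using one chamber of the building. This gives generic entailments of Serre weights in arbitrary rank. In their weak form they hold for every Hecke eigensystem, over any number field, for split groups whose Dynkin diagram contains $A_3$ (in type $E_8$, for the compact form). No Shimura variety or Galois representation is needed. For definite unitary groups of rank $n\ge 4$, under the Taylor--Wiles hypotheses, we show that a generic lowest alcove weight entails each of at least $2^{\lfloor n/4\rfloor}-1$ other weights. For $n=4$ this is the entailment predicted by the Breuil--M\'ezard cycles.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

This article has two aims. One is to prove generic entailments of Serre weights for groups of arbitrarily large rank. The other is to show that these entailments are forced by the representation theory of the $p$-adic group.

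Let $W(\m)$ be the set of Serre weights in which a mod $p$ Hecke eigensystem $\m$ occurs. Following \cite{GHS}, a weight $\sigma$ \emph{entails} $\sigma'$ if $\sigma\in W(\m)$ always implies $\sigma'\in W(\m)$. Following \cite{O2}, there is a \emph{weak entailment} if $\sigma\in W(\m)$ always implies that $W(\m)$ has a second element, which may depend on $\m$.

The first example for generic weights is due to Ortiz \cite{O1}, who proved a weak entailment for $\GSp_4$ using theta operators on the Siegel threefold. He later sharpened it to an entailment \cite{O3}. He also proved a weak entailment for $\GL_4$, for generic non-Eisenstein eigensystems on compact $U(3,1)$ Shimura varieties \cite{O2}. The expected statement for $\GL_4$ is that a lowest alcove weight entails the linked weight in the top restricted alcove. This prediction comes from computations of Breuil--M\'ezard cycles by Le Hung and Lin, based on \cite{FLH}; see \cite[\S1]{O2}. The geometric method needs the constituents of dual Weyl modules, and \cite{O1} names this as the obstacle to groups of large rank.

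Let $G/\Z_p$ be split reductive, with connected center, simply connected derived group and irreducible root system. Let $\Delta$ be the set of simple roots, and let $\eta$ be a weight pairing to $1$ with every simple coroot. Fix a $p$-restricted weight $\lambda$. Let $J=\{\alpha_1,\alpha_2,\alpha_3\}\subseteq\Delta$ be a subdiagram of type $A_3$ with middle node $\alpha_2$, and put $a_i=\langle\lambda+\eta,\alpha_i^\vee\rangle$. We call $J$ \emph{small} if $a_1+a_2+a_3<p$. A \emph{small family} is a set $\J$ of mutually orthogonal small subdiagrams. We put
\begin{equation}\label{shift}
\delta_J=(p-a_1)\alpha_1+p\alpha_2+(p-a_3)\alpha_3,\qquad \lambda_\J=\lambda+\sum_{J\in\J}\delta_J ,
\end{equation}
and we write $F(\lambda_\J)$ for the Serre weight whose highest weight is congruent to $\lambda_\J$ modulo $p-1$. For generic $\lambda$ these weights are pairwise distinct. If $\lambda$ is in the lowest alcove, every subdiagram of type $A_3$ is small. For $\GL_n$, a small subdiagram exists in a proportion at least $1-(5/6)^{\lfloor n/4\rfloor}$ of the restricted alcoves.

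As in \cite{LLHLM}, we say that $\kappa$ \emph{covers} $\sigma$ if every Deligne--Lusztig representation whose reduction contains $\kappa$ also contains $\sigma$. Let $\Sigma(\lambda)$ be the set of weights which occur in a common principal series with $F(\lambda)$ but do not cover it.

\begin{theorem}[Theorem \ref{arithmetic}]\label{thmA}
Let $\mathbf G$ be a connected reductive group over a number field $E$, and $v$ a place with $E_v=\Q_p$ and $\mathbf G_{E_v}=G_{\Q_p}$. In type $E_8$ assume that $\mathbf G$ is compact at infinity. Let $\lambda$ be generic, $\J$ a non-empty small family, and $\m$ any mod $p$ eigensystem in the cohomology of the locally symmetric spaces $Y_K$ of $\mathbf G$.
\begin{enumerate}
\item If $F(\lambda)\in W(\m)$, then $W(\m)$ contains another weight.
\item Suppose that $W(\m)\cap\Sigma(\lambda)=\emptyset$, and let $i_0$ be the lowest degree in which $\m$ occurs in some weight. Then
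\[
\dim H^{i_0}(Y_K,F(\lambda_\J)^\vee)_\m\ \ge\ \dim H^{i_0}(Y_K,F(\lambda)^\vee)_\m .
\]
\end{enumerate}
\end{theorem}

This applies to torsion classes for $\GL_n$ over any number field, to Siegel modular varieties of genus at least $4$, to groups of type $E_6$, $E_7$, $E_8$, and to Eisenstein ideals. When $\m$ has a Galois representation, the weights in $\Sigma(\lambda)$ should be modular only on a proper closed subset of the component of the Emerton--Gee stack labelled by $F(\lambda)$. Patching lets us work at the generic point of that component, and then the hypothesis in (2) disappears.

\begin{theorem}[Theorem \ref{unitary}]\label{thmB}
Let $\overline r$ be an automorphic Galois representation for a definite unitary group which is $\GL_n(\Q_p)$ at $v$, with $n\ge4$. Assume the Taylor--Wiles hypotheses, in the sense of \S\ref{patched}. Let $\lambda$ be generic in the lowest alcove. If $\overline r$ is modular of weight $F(\lambda)$, then it is modular of weight $F(\lambda_\J)$ for every small family $\J$. This gives at least $2^{\lfloor n/4\rfloor}-1$ further weights. For $n=4$,
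\[
F(a,b,c,d)\quad\text{entails}\quad F(b+p-1,\ a+1,\ d-1,\ c-p+1).
\]
\end{theorem}

The case $n=4$ is the prediction above. There is no assumption on $\overline r$ at $v$. When $\overline r$ is tame and sufficiently generic at $p$, all its weights are known by \cite{LLHLM}, so the main case of interest is the wildly ramified one. Both theorems come from a local statement, in which $K=G(\Z_p)$.

\begin{theorem}[Theorem \ref{local}]\label{thmC}
Let $\lambda$ be generic and $\J$ a small family. Let $\pi$ be a smooth mod $p$ representation of $G(\Q_p)$, injective over $K$ if $G$ has type $E_8$. If $\Ext^i_K(\kappa,\pi)=0$ for $i=0,1$ and all $\kappa\in\Sigma(\lambda)$, then
\[
\dim\Hom_K(F(\lambda_\J),\pi)\ \ge\ \dim\Hom_K(F(\lambda),\pi).
\]
\end{theorem}

In particular, if $\lambda$ has a small subdiagram, then the $K$-action on the injective envelope of $F(\lambda)$ does not extend to $G(\Q_p)$. For $\GL_2$ such extensions exist, and they underlie the constructions of \cite{BP}.

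Here is the idea of the proof. Suppose that a representation of $\GL_4(\Q_p)$ restricts on $K$ to the injective envelope of a generic lowest alcove weight. A certain eigenspace for the Iwahori subgroup then has dimension $3$. The four walls of the fundamental chamber define four subspaces of it, two lines and two planes. Any two walls have a common vertex, so the relative position of any two subspaces can be computed in $\GL_4(\F_p)$. One finds that the lines are distinct, the planes are distinct, and each line lies in each plane. This is impossible. The operator of \S\ref{sec3} turns the contradiction into an injection. To reach higher rank we pass to a Levi subgroup by taking ordinary parts, so we never need decomposition numbers beyond type $A_3$.

The operator is built from the weight cycling operator of Buzzard and Emerton--Gee--Herzig \cite{EGH}. What is new is the subspace on which we apply it, and the bound on its kernel. The passage to a Levi subgroup adapts constructions of Emerton \cite{Em}, Herzig \cite{He11} and Henniart--Vign\'eras \cite{HV}.

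Our results have some limits. We do not classify all generic entailments, and we do not know whether Theorem \ref{thmA}(2) holds without its hypothesis. We do not treat non-split groups, larger residue fields, or the types $B_2,B_3,C_3,F_4,G_2$. In particular we do not recover the results of \cite{O1,O3}.

In \S\ref{sec2} we collect what we need about finite reductive groups. In \S\ref{sec3} we construct the operator for $\GL_4$, and in \S\ref{sec4} we prove Theorem \ref{thmC}. The global entailments are deduced in \S\ref{sec5}.

\section{Set up}\label{sec2}

\subsection{Weights and principal series}
Coefficients lie in an algebraic extension $\F$ of $\F_p$. In this section the root system of $G$ may be reducible, so that everything also applies to Levi subgroups. Fix $T\subset B\subset G$, with $X=X^*(T)$, roots $\Phi$, and Weyl group $W$ with longest element $w_0$. Put $X^0=X^W$.

A quantity is \emph{bounded} if it lies in a finite set depending only on the root datum. We call $\xi\in X$ \emph{deep} if $\xi/p$ lies in a fixed compact set and every $\langle\xi,\gamma^\vee\rangle$, $\gamma\in\Phi$, has distance more than $D$ from $p\Z$. A restricted weight $\lambda$ is \emph{generic} if $\lambda+\eta$ is deep; the compactness can be arranged by changing $\lambda$ modulo $(p-1)X^0$. The constant $D$ depends only on the root datum and is large compared with all the bounded quantities below. We allow it to drop by a bounded amount finitely many times. In particular $p$ is large.

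\begin{lemma}\label{rigid}
Let $\xi$ be deep, $u\in W$ and $r\in\{p,p-1\}$. If $u\xi-\xi=r\omega+\epsilon$ with $\omega,\epsilon\in X$ and $\epsilon$ bounded, then $u=1$ and $\omega=\epsilon=0$.
\end{lemma}
\begin{proof}
The element $\omega$ is bounded, so we may take $r=p$. The group $X/\Z\Phi$ is torsion free because the center is connected. As $p$ is large, $\omega\in\Z\Phi$. So an element of $p\Z\Phi\rtimes W$ moves $\xi$ by a bounded amount. It fixes the alcove of $\xi$, and hence it is trivial.
\end{proof}

In \eqref{shift} we have $\lambda_\J\equiv(\prod_J s_{\alpha_1}s_{\alpha_3})\lambda+\sum_J\alpha_2$ modulo $p-1$. By the lemma, $F(\lambda_\J)$ determines the product and the sum, and so it determines $\J$.

We write $\Ind$ for parabolic induction between groups of $\F_p$-points. Its constituents do not depend on the choice of parabolic with a given Levi factor. Call $\mu\in X$ \emph{regular} if $p-1\nmid\langle\mu,\gamma^\vee\rangle$ for all $\gamma\in\Phi$. For regular $\mu$ we use the following standard facts \cite{CL}, where $T_w$ denotes the usual Hecke operator on $B(\F_p)$-eigenvectors.
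\begin{enumerate}
\item[(P1)] $\Ind_B^G\mu$ has irreducible cosocle, denoted $F(\mu)$. This is the image of the intertwining operator attached to $w_0$. Thus for an eigenvector $v$ of regular character, $T_{w_0}v$ is zero or generates an irreducible representation.
\item[(P2)] Let $M_\beta$ be the Levi subgroup with roots $\pm\beta$. Its principal series for $\mu$ has two constituents $\tau_\beta,\tau_{-\beta}$, where $\tau_\beta$ is the cosocle when $\beta$ is taken to be positive. In semisimple rank one, $T_sv=0$ if and only if $v$ is zero or generates an irreducible representation.
\end{enumerate}

For restricted $\lambda$ put $\hat\lambda=\lambda-(p-1)\eta$ and
\[
q_\lambda=\sum_{\mu\in X}[\widehat Z_1(\mu):\widehat L_1(\lambda)]\,e^{\mu-(p-1)\eta}.
\]
Here $\widehat Z_1$ and $\widehat L_1$ are the baby Verma and simple $G_1T$-modules with the given highest weights. We need three facts from \cite[II.9, II.11]{Ja}, \cite[Ch.~10]{Hu}, \cite{Ja81} and \cite[Appendix]{He09}.
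\begin{enumerate}
\item[(Q1)] $q_\lambda$ is $W$-invariant. Its exponents lie in $W\hat\lambda+p\Z\Phi$ and are $\ge\hat\lambda$, and $e^{\hat\lambda}$ has coefficient $1$. If $\mu-(p-1)\eta$ is an exponent, then $\lambda\uparrow\mu$.
\item[(Q2)] For a standard Levi subgroup $L$, the part of $q_\lambda$ supported on $\hat\lambda+\Z\Phi_L$ is the corresponding element for $L$.
\item[(Q3)] The projective cover of $F(\lambda)$ is a summand of a projective $G(\F_p)$-module with Brauer character $\mathrm{St}\cdot q_\lambda$. For generic $\lambda$ it is the whole module.
\end{enumerate}

\subsection{Deligne--Lusztig representations}
We put Jantzen's generic decomposition pattern \cite{Ja81} in a form suited to computation. Label the rational maximal tori $T_w$ so that $T_w(\F_p)$ has character group $X/(p-w)X$. Fix a deep base point $\xi$. For bounded $\mu$, let $R(w,\mu)$ be the reduction of the Deligne--Lusztig representation $\pm R_{T_w}(\xi+\mu)$. Thus $R(1,0)$ is the principal series of $\xi$.

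\begin{defn}
Let $\nu\in X$ be bounded, and let $f=\sum f_\omega x^\omega\in\Z[X]$ have bounded support. The weight $F(\lambda)$ has \emph{symbol} $(\nu,f)$ if
\[
q_\lambda=\sum_\omega f_\omega\sum_{u\in W}e^{u(\xi+\nu+p\omega)} .
\]
We then write $F(\lambda)=(\nu,f)$. For bounded $\epsilon\in X^0$ we have $(\nu,f)=(\nu-\epsilon,x^\epsilon f)$.
\end{defn}

\begin{lemma}\label{pattern}
Every constituent of $R(w,\mu)$ is generic and has a symbol. If $\kappa=(\nu,f)$, then
\[
[R(w,\mu):\kappa]=f_{w^{-1}(\mu-\nu)},
\]
and $\kappa$ occurs in no other Deligne--Lusztig character.
\end{lemma}
\begin{proof}
By \cite[Prop.~7.3]{DL}, the inner product of $\mathrm{St}\cdot q_\lambda$ with $\pm R_{T_w}(\theta)$ counts, with multiplicity, the exponents of $q_\lambda$ which restrict to $\theta$. So if $F(\lambda)$ occurs in $R(w,\mu)$, then by (Q3) some exponent equals $\xi+\mu+(p-w)\omega$. Here $\omega$ is bounded. By (Q1) the weight is generic and has a symbol.

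By Lemma \ref{rigid}, an equality $u(\xi+\nu+p\omega')=\xi+\mu+(p-w)\omega$ forces $u=1$, $\omega'=\omega$ and $\mu-\nu=w\omega$. This gives the formula. Finally, if $\theta$ is the restriction of $u(\xi+\nu+p\omega)$, then conjugating $(T_w,\theta)$ by $u^{-1}$ puts it in our family.
\end{proof}

It follows that
\begin{equation}\label{cover}
(\nu,f)\text{ covers }(0,g)\iff W\nu+\supp f\subseteq\supp g .
\end{equation}

\begin{lemma}\label{covering}
Let $\lambda$ be generic.
\begin{enumerate}
\item $F(\lambda)$ occurs once in $\Ind_B^G\lambda$, and all the other constituents lie in $\Sigma(\lambda)$.
\item If $\lambda$ is in the lowest alcove, then $F(\lambda)$ covers no other weight.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\xi=\hat\lambda$. Then $F(\lambda)=(0,g)$, where $g$ has constant term $1$. So $F(\lambda)$ occurs once in every $R(w,0)$.

(1) Suppose that $\kappa=(\nu,f)$ occurs in $R(1,0)$ and covers $F(\lambda)$. Then $-\nu\in\supp f$, so $\hat\lambda+p(w\nu-\nu)$ is an exponent of $q_\lambda$ for all $w$. Let $\alpha\in\Delta$ and $k=-\langle\nu,\alpha^\vee\rangle$. Both $\hat\lambda+pk\alpha$ and its image under $s_\alpha$ are exponents, so both are $\ge\hat\lambda$. This gives $0\le pk\le-\langle\hat\lambda,\alpha^\vee\rangle<p$. Hence $\nu\in X^0$, and we may take $\nu=0$. Now the exponents for $\kappa$ include $\hat\lambda$ and are among those of $q_\lambda$. So the lowest one is $\hat\lambda$, and $\kappa=F(\lambda)$.

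(2) Suppose that $F(\lambda)$ covers $F(\mu)=(\nu,f)$. Then $-W\nu\subseteq\supp f$. Let $\nu^+\in W\nu$ be dominant. By (Q1), $\mu\uparrow\lambda+\nu-p\nu^+$. The function $d(\mu)=\sum_{\gamma>0}\lfloor\langle\mu+\eta,\gamma^\vee\rangle/p\rfloor$ is strictly increasing for $\uparrow$ on weights inside alcoves \cite[II.6.6]{Ja}. So $0\le d(\mu)\le-\sum_{\gamma>0}\langle\nu^+,\gamma^\vee\rangle$. Hence $\nu\in X^0$ and $\mu=\lambda-(p-1)\nu$.
\end{proof}

The next lemma computes multiplicities in parabolic inductions.

\begin{lemma}\label{restriction}
Let $M\supseteq T$ be a Levi subgroup and $\kappa=(\nu,f)$. Suppose that the part of $f$ supported on $-\nu+\Z\Phi_M$ equals
\[
\sum_i\Big(\sum_{\nu'\in O_i}x^{\nu'}\Big)\cdot h_i ,
\]
where each $O_i$ is a $W_M$-orbit and each $(\nu+\nu',h_i)$ is the symbol of a weight of $M$. Then for every constituent $\tau$ of $R_M(1,0)$, the multiplicity $[\Ind\tau:\kappa]$ is the number of pairs $(i,\nu')$ with $\tau=(\nu+\nu',h_i)$.
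\end{lemma}
\begin{proof}
For any weight $\tau$ of $M$ put $a_\tau=[\Ind\tau:\kappa]\ge0$, and let $b_\tau$ be the number of pairs. For $w\in W_M$, transitivity of induction gives
\[
\sum_\tau a_\tau[R_M(w,\mu):\tau]=[R(w,\mu):\kappa]=f_{w^{-1}(\mu-\nu)} .
\]
Let $\mathcal F$ be the set of $R_M(w,\mu)$ with $\mu\in\Z\Phi_M$ for which this is non-zero. Let $S$ be the set of $\tau$ with $a_\tau\ne0$ which occur in a member of $\mathcal F$. By Lemma \ref{pattern} and positivity, the elements of $S$ occur only in members of $\mathcal F$.

Therefore $\sum_{\tau\in S}a_\tau[R:\tau]=\sum_\tau b_\tau[R:\tau]$ for every Deligne--Lusztig character $R$ of $M$: both sides equal $f_{w^{-1}(\mu-\nu)}$ on $\mathcal F$, and both vanish elsewhere. A virtual projective character orthogonal to all Deligne--Lusztig characters vanishes on every rational maximal torus, so it is zero. Hence the two sums have the same coefficients.
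\end{proof}

\section{\texorpdfstring{Construction of the operator for $\GL_4$}{Construction of the operator for GL4}}\label{sec3}

Let $G=\GL_4$ and $\eta=(3,2,1,0)$. Let $\lambda_0=(a,b,c,d)$ be generic in the lowest alcove. The weight given by \eqref{shift} is
\[
\lambda_5=(b+p-1,\ a+1,\ d-1,\ c-p+1).
\]
We take as base point $\xi=\hat\lambda_5=(b+2-2p,\ a+3-2p,\ d-p,\ c+1-p)$. It satisfies $\xi_1<\xi_2<\xi_3<\xi_4<\xi_1+p$.

\subsection{The principal series}
For $\GL_m$ with $m\le4$ and $\xi_1<\dots<\xi_m<\xi_1+p$, the symbols are as follows. The element $\nu$ is arbitrary. Up to a power of $x_1\cdots x_m$, the polynomial is obtained from a \emph{basic} one by iterating $f\mapsto x_1f(x_2,\dots,x_m,x_1)$. This operation corresponds to replacing $\xi$ by $(\xi_2,\dots,\xi_m,\xi_1+p)$. There is one basic polynomial for each restricted alcove. For $m=2$ it is $1$. For $m=3$ they are $1$ and $1+x_1/x_3$. For $m=4$ they are
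\begin{gather*}
g_5=1,\qquad g_4=1+\frac{x_1}{x_4},\qquad g_3=g_4+\frac{x_1}{x_3},\qquad g_2=g_4+\frac{x_2}{x_4},\\
g_1=2+\frac{x_1}{x_4}+\frac{x_1}{x_3}+\frac{x_2}{x_4}+\frac{x_2}{x_3},\\
g_0=3+2\frac{x_1}{x_4}+\frac{x_1}{x_3}+\frac{x_2}{x_4}+\frac{x_1}{x_2}+\frac{x_3}{x_4}+\frac{x_2}{x_3}+\frac{x_3}{x_2}.
\end{gather*}

These are the generic decomposition patterns of types $A_1,A_2,A_3$. For large $p$ they are given by Lusztig's formula \cite{Lu,AJS}: if $\hat\lambda=y'\xi$ and $y\xi$ are antidominant, with $y,y'$ in the affine Weyl group, then $e^{y\xi}$ has coefficient $P_{w_0y,w_0y'}(1)$ in $q_\lambda$. Writing $s_{ij}$ for the exchange of $x_i$ and $x_j$, the Kazhdan--Lusztig recursion reads
\[
g_3=(1+s_{34})g_4-g_5,\quad g_2=(1+s_{12})g_4-g_5,\quad g_1=(1+s_{12})g_3,\quad g_0=(1+s_{23})g_1-g_5 .
\]
We have $F(\lambda_5)=(0,g_5)$. Since $\hat\lambda_0$ is a permutation of $\xi+p(e_3-e_2)$, we also have $F(\lambda_0)=(0,g_0)$.

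\begin{lemma}\label{list}
A constituent of $R(1,0)$ which covers $F(\lambda_0)$ is one of
\[
(0,g_0),\ \dots,\ (0,g_5),\qquad(-e_1,x_1),\qquad(e_4,x_4^{-1}).
\]
\end{lemma}
\begin{proof}
Let $(\nu,f)$ be such a weight. By \eqref{cover}, $W\nu+\supp f$ lies in $S=\{0\}\cup\Phi^+\cup\{e_3-e_2\}$. If $\nu\in X^0$ we may take $\nu=0$. Then $f$ has total degree $0$, so it is basic.

Suppose that $\nu\notin X^0$. The first coordinates of elements of $S$ are $0$ or $1$. So we may assume that $\nu$ has $k$ entries equal to $-1$ and the others $0$, with $1\le k\le3$. Let $\omega\in\supp f$. Both $\omega_i$ and $\omega_i-1$ occur as $i$th coordinates in $S$. Hence $\omega_1=1$, $\omega_4=0$ and $\omega_2,\omega_3\in\{0,1\}$. Also $\sum\omega_i=k$. If $k=2$, then $W\nu+\omega$ contains a vector with four non-zero entries, which is impossible. So $f=x_1$ or $f=x_1x_2x_3$. Finally $\nu=-\omega$, because the weight occurs in $R(1,0)$.
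\end{proof}

Write $\tau_{ij}$ for the weight $\tau_{e_i-e_j}$ of (P2), with $\mu=\xi$. For $i<j$ we have $\tau_{ij}=(0,1)$ and $\tau_{ji}=(-e_i,x_i)$.

Let $M\supseteq T$ be a Levi subgroup of semisimple rank two. We name it by its non-trivial blocks of indices. By the list above, $R_M(1,0)$ is multiplicity free. So if $i<j$ lie in the same block, each constituent $\tau$ occurs in exactly one of $\Ind^M\tau_{ij}$ and $\Ind^M\tau_{ji}$. In the second case we call $ij$ an \emph{inversion} of $\tau$. For a block $i<j<k$, Lemma \ref{restriction} gives the following inversions.
\[
\begin{array}{c|c||c|c}
(0,1)&\emptyset&(-e_i,\ x_i+x_j)&\{ik\}\\
(-e_i,\ x_i)&\{ij,ik\}&(-e_j,\ x_i+x_j)&\{jk\}\\
(e_k,\ x_k^{-1})&\{ik,jk\}&(e_j,\ x_j^{-1}+x_k^{-1})&\{ij\}\\
&&(e_k,\ x_j^{-1}+x_k^{-1})&\{ik\}
\end{array}
\]

Now we apply Lemma \ref{restriction} to $M\subset\GL_4$ and $\kappa=(0,f)$. The third column below is the part of $f$ supported on $\Z\Phi_M$. The last column lists, by their inversions, the constituents $\tau$ of $R_M(1,0)$ with $[\Ind\tau:\kappa]\ne0$. Each of these multiplicities is $1$.
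\begin{equation}\label{table}
{\small\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|l|l}
f&M&\text{expansion}&\text{inversions}\\ \hline
g_0&123&1+(x_1+x_2+x_3)\cdot(x_2^{-1}+x_3^{-1})&\emptyset,\{12\},\{13\}\\
g_0&234&1+(x_2^{-1}+x_3^{-1}+x_4^{-1})\cdot(x_2+x_3)&\emptyset,\{24\},\{34\}\\
g_0&124&1+(x_1^{-1}+x_2^{-1}+x_4^{-1})\cdot x_1+(x_1+x_2+x_4)\cdot x_4^{-1}&\emptyset,\{12,14\},\{14,24\}\\
g_0&134&1+(x_1^{-1}+x_3^{-1}+x_4^{-1})\cdot x_1+(x_1+x_3+x_4)\cdot x_4^{-1}&\emptyset,\{13,14\},\{14,34\}\\
g_0&12|34&1+(x_1^{-1}+x_2^{-1})\cdot x_1+(x_3^{-1}+x_4^{-1})\cdot x_3&\emptyset,\{12\},\{34\}\\
g_0&13|24&1+(x_1^{-1}+x_3^{-1})\cdot x_1+(x_2^{-1}+x_4^{-1})\cdot x_2&\emptyset,\{13\},\{24\}\\
g_1&13|24&(x_1^{-1}+x_3^{-1})\cdot x_1+(x_2^{-1}+x_4^{-1})\cdot x_2&\{13\},\{24\}
\end{array}}
\end{equation}

\begin{notation}
Let $V$ be a representation of $\GL_4(\F_p)$, and let $ijkl$ be an ordering of $1,2,3,4$. Let $V_{ijkl}$ be the eigenspace of $B(\F_p)$ with character $(\xi_i,\xi_j,\xi_k,\xi_l)$. A string $S$ of consecutive letters of $ijkl$ determines a standard parabolic, whose only non-trivial block consists of the positions of $S$. Let $[S]\subseteq V_{ijkl}$ be the set of vectors which are zero or generate an irreducible representation of this parabolic. By Frobenius reciprocity, $[S]$ is the subspace of maps from the principal series which factor through the induction of the cosocle for the Levi subgroup.
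\end{notation}

\begin{prop}\label{subspaces}
Let $\kappa$ be a constituent of $R(1,0)$ which covers $F(\lambda_0)$, and let $V$ be its injective envelope over $\GL_4(\F_p)$.
\begin{enumerate}
\item In $V_{2134}$, the space $[21]\cap[134]$ has dimension $1$ if $\kappa=F(\lambda_0)$, and is zero otherwise.
\item In $V_{1342}$, the space $[134]/([134]\cap[42])$ has dimension at most $1$ if $\kappa=F(\lambda_5)$, and is zero otherwise.
\item In $V_{4213}$, we have $[42]\cap[21]=0$.
\end{enumerate}
\end{prop}
\begin{proof}
For every finite-dimensional $A$ we have $\dim\Hom(A,V)=[A:\kappa]$. Thus $\dim[ij]=[\Ind\tau_{ij}:\kappa]$. Likewise $\dim[134]=[\Ind\tau_{134}:\kappa]$, where $\tau_{134}=(0,1)$ is the weight of the Levi subgroup $134$ with no inversions. In particular $[134]=0$ if $[\Ind\tau_{14}:\kappa]=0$.

Two strings of length two determine a Levi subgroup $M$ of semisimple rank two. The intersection of their subspaces is represented by the induction of the largest common quotient of two quotients of the principal series of $M$. That principal series is multiplicity free. So the intersection has dimension $\sum[\Ind\tau:\kappa]$, summed over the $\tau$ for which each of the two pairs is an inversion exactly when its string is decreasing. We now go through Lemma \ref{list}.

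Let $\kappa=(0,g_0)$. We have $[134]\subseteq[13]\cap[34]$, and by row $134$ of \eqref{table} both spaces are lines. So they are equal. By rows $123$ and $12|34$, the spaces $[21]$, $[21]\cap[13]$ and $[21]\cap[34]$ are lines. Hence $[21]=[134]$ in $V_{2134}$. By rows $234$ and $13|24$, the spaces $[42]$, $[42]\cap[34]$ and $[42]\cap[13]$ are lines. Hence $[42]=[134]$ in $V_{1342}$. Row $124$ gives $[42]\cap[21]=0$.

Let $\kappa=(0,g_i)$ with $i\ge1$. The part of $g_i$ supported on $\Z(e_1-e_2)$ is constant. So $[21]=0$, which gives (1) and (3). For (2) there are three cases.
\begin{itemize}
\item If $i=1$, the last row of \eqref{table} shows that $[13]$ and $[13]\cap[42]$ are lines. So $[134]\subseteq[13]\subseteq[42]$.
\item If $i=2,3,4$, the part of $g_i$ supported on $\Z(e_1-e_4)$ is $(x_1^{-1}+x_4^{-1})\cdot x_1$. So $[\Ind\tau_{14}:\kappa]=0$, and $[134]=0$.
\item If $i=5$, then $V_{1342}$ is a line.
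\end{itemize}

Finally, let $\kappa=(-e_1,x_1)$ or $(e_4,x_4^{-1})$. In both cases $[\Ind\tau_{14}:\kappa]=0$, so $[134]=0$. In the first case $[42]=0$, and in the second $[21]=0$.
\end{proof}

\subsection{The operator and its kernel}
Let $\pi$ be a smooth representation of $\GL_4(\Q_p)$. Put $V=\pi^{K_1}$, where $K_1\subset K$ is the first congruence subgroup. Then $V_{ijkl}$ is an eigenspace of the Iwahori subgroup $I$. The element
\[
\Pi=\begin{pmatrix}0&1_3\\p&0\end{pmatrix}
\]
normalizes $I$ and rotates the affine Dynkin diagram. It gives an isomorphism $V_{ijkl}\to V_{jkli}$, which identifies the subspaces $[jk]$, $[kl]$ and $[jkl]$ of the source with those of the target.

\begin{defn}
Let $\Theta$ be the map induced by $\Pi$ from the subspace $[21]\cap[134]$ of $V_{2134}$ to the subquotient $[134]/([134]\cap[42])$ of $V_{1342}$.
\end{defn}

\begin{lemma}\label{kernel}
The element $\Pi^3$ embeds $\ker\Theta$ in the subspace $[42]\cap[21]$ of $V_{4213}$.
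\end{lemma}
\begin{proof}
If $\Theta v=0$, then $\Pi v\in[42]$ in $V_{1342}$. So $\Pi^2v\in[42]$ in $V_{3421}$, and $\Pi^3v\in[42]$ in $V_{4213}$. Since $\Pi^4$ is central, $\Pi^4v\in[21]$ in $V_{2134}$. Hence $\Pi^3v\in[21]$ as well.
\end{proof}

\begin{theorem}\label{GL4}
Suppose that $\Ext^i_{\GL_4(\F_p)}(\kappa,\pi^{K_1})=0$ for $i=0,1$ and every constituent $\kappa$ of $R(1,0)$ which does not cover $F(\lambda_0)$. Then $\Theta$ induces an injection
\[
\Hom_K(F(\lambda_0),\pi)\hookrightarrow\Hom_K(F(\lambda_5),\pi),
\]
which commutes with all endomorphisms of $\pi$.
\end{theorem}
\begin{proof}
As functors of $V$, the subspaces above are represented by quotients of principal series. Let $A_1$ represent $[21]\cap[134]$, and let $A_3$ represent $[42]\cap[21]$. Let $A_2$ be the kernel of the surjection from the module representing $[134]\subseteq V_{1342}$ to the one representing $[134]\cap[42]$. Then $\Theta$ gives a map
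\[
\Hom(A_1,V)\to\Hom(A_2,V),
\]
whose kernel embeds in $\Hom(A_3,V)$ by Lemma \ref{kernel}.

Proposition \ref{subspaces} describes the constituents of the $A_j$ which cover $F(\lambda_0)$. In $A_1$ there is exactly one, namely $F(\lambda_0)$. In $A_2$ there is at most one, namely $F(\lambda_5)$. In $A_3$ there is none. By hypothesis, $\Hom(-,V)$ is unchanged when we remove a submodule or a quotient having no such constituents. Hence $\Hom(A_1,V)=\Hom(F(\lambda_0),V)$, the space $\Hom(A_2,V)$ embeds in $\Hom(F(\lambda_5),V)$, and $\Hom(A_3,V)=0$.
\end{proof}

\section{Extension to groups of arbitrary rank}\label{sec4}

Let $G$ be as in the introduction, $\lambda$ a generic weight, and $\J=\{J_1,\dots,J_k\}$ a non-empty small family. Let $P=LU$ be the standard parabolic whose Levi factor has simple roots $\bigcup J_i$.

Let $I$ be the Iwahori subgroup and $I_1$ its pro-$p$ radical. For $g\in G(\Q_p)$ normalizing $T$, and $v$ fixed by $I_1$, put
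\[
T_gv=\sum_{u\in I_1/(I_1\cap gI_1g^{-1})}ugv .
\]
We have $T_gT_h=T_{gh}$ when the lengths add. On eigenvectors of $I$, the choice of a lift of an element of the extended affine Weyl group only changes $T_g$ by a non-zero scalar, and we ignore it.

\subsection{Ordinary parts}
Choose a cocharacter $\zeta$ of $T$ orthogonal to the roots of $L$ and positive on the other simple roots. Put $z=\zeta(p)$ and $U_0=U(\Z_p)$. Let $\pi$ be a smooth representation of $G(\Q_p)$. The monoid of $m\in L(\Q_p)$ with $mU_0m^{-1}\subseteq U_0$ acts on $\pi^{U_0}$ by $t_mv=\sum_{u\in U_0/mU_0m^{-1}}umv$; see \cite[\S3.1]{Em}. The localization
\[
\pi_L=\pi^{U_0}[t_z^{-1}]
\]
is a smooth representation of $L(\Q_p)$.

Let $\PP\subseteq K$ be the parahoric attached to $P$, let $\PP_1$ be its pro-$p$ radical, and let $L_1\subset L(\Z_p)$ be the first congruence subgroup. A high power of $t_z$ sends any vector fixed by $L_1U_0$ into $\pi^{\PP_1}$, because $z$ expands the opposite unipotent radical. Hence
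\begin{equation}\label{control}
\pi_L^{L_1}=\pi^{\PP_1}[t_z^{-1}].
\end{equation}
On $\pi^{I_1}$ we have $t_z=T_z$. The next lemma is a form of the comparison between compact and parabolic induction in \cite{He11,HV}.

\begin{lemma}\label{ordinary}
Let $\mu\in X$ be regular and $i\in\{0,1\}$. Then $\Ext^i_{L(\F_p)}(F_L(\mu),\pi_L^{L_1})$ embeds, functorially in $\pi$, in a direct limit of copies of $\Ext^i_K(F(\mu),\pi)$.
\end{lemma}
\begin{proof}
The functor $H=\Hom_\PP(F_L(\mu),-)$ on smooth representations of $G(\Q_p)$ contains the subfunctor $H'=\Hom_K(F(\mu),-)$. We claim that $t_z$ maps $H$ into $H'$.

It suffices to check this on the universal element, which lies in the compact induction of $F_L(\mu)$ from $\PP$. Let $w_L$ be the longest element of $W_L$. By (P1) this compact induction embeds in the compact induction of $w_L\mu$ from $I$, where the highest weight vector becomes $T_{w_L}v'$ for some eigenvector $v'$. The lengths add in the product $zw_L$, and $(zw_L)^{-1}$ sends every element of $\Delta$ to a negative affine root. So $zw_L=w_0y$ with lengths adding. Thus $T_zT_{w_L}v'=T_{w_0}T_yv'$, and the claim follows from (P1).

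The derived functors of $H$ and $H'$ are $\Ext^i_\PP(F_L(\mu),-)$ and $\Ext^i_K(F(\mu),-)$. By the claim they become isomorphic after inverting $t_z$. For $i\le1$, inflation embeds $\Ext^i_{L(\F_p)}(F_L(\mu),\pi^{\PP_1})$ in $\Ext^i_\PP(F_L(\mu),\pi)$, compatibly with $t_z$. We conclude by \eqref{control}.
\end{proof}

\begin{lemma}\label{injective}
Suppose that $\Hom_K(\kappa,\pi)=0$ for all $\kappa\in\Sigma(\lambda)$. In type $E_8$ suppose also that $\pi$ is injective over $K$. Then $\Hom_K(F(\lambda),\pi)$ embeds in $\Hom_{L(\F_p)}(F_L(\lambda),\pi_L^{L_1})$.
\end{lemma}
\begin{proof}
By \eqref{control} it suffices to show that $T_z$ is injective on the eigenspace $\pi^{I=\lambda}$. We use the following claim. Let $a$ be a simple affine root with gradient $\alpha$, and let $w\in W$ satisfy $w^{-1}\alpha<0$. Then $T_{s_a}$ is injective on $\pi^{I=w\lambda}$.

Granting this, take a reduced expression $z=s_{a_1}\cdots s_{a_r}\omega$, with $\omega$ of length zero, and put $y_j=s_{a_{j+1}}\cdots s_{a_r}\omega$. Then $y_j^{-1}a_j$ is a positive affine root which $z$ makes negative. Since $\zeta$ is dominant, its gradient is negative. So the claim applies to each factor of $T_z=T_{s_{a_1}}\cdots T_{s_{a_r}}T_\omega$ in turn.

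We prove the claim. Let $\PP_a$ be the parahoric generated by $I$ and $s_a$. By (P2) the kernel is $\Hom_{\PP_a}(\tau,\pi)$, where $\tau$ is the cosocle of the induction of $w\lambda$ from $I$ to $\PP_a$.

First let $a\in\Delta$, and put $\beta=w^{-1}\alpha$. The induction of $\tau$ to $K$ has the same constituents as $\Ind\tau_\beta$, where $\tau_\beta$ is formed with $\mu=\lambda$. The intertwining operator of (P1) is a composite of rank one operators, one for each $\gamma>0$, whose images have the same constituents as $\Ind\tau_\gamma$. So $F(\lambda)$ occurs in $\Ind\tau_{-\beta}$. By Lemma \ref{covering}(1), all constituents of $\Ind\tau_\beta$ then lie in $\Sigma(\lambda)$, and the kernel is zero.

Now let $a\notin\Delta$. Outside type $E_8$, the diagram of $G$ has a non-trivial fundamental group, since it contains $A_3$. As the center of $G$ is connected, an element of length zero carries $a$ into $\Delta$. Conjugating by it reduces us to the first case.

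In type $E_8$, let $a'\in\Delta$ be adjacent to $a$. Let $\mathcal Q$ be the parahoric attached to $\{a,a'\}$, which has type $A_2$, and choose $u$ in its Weyl group with $ua=a'$. The inductions to $\mathcal Q$ of $\tau$ from $\PP_a$, and of its conjugate by $u$ from $\PP_{a'}$, have the same constituents. The representation $\pi$ is injective over $I_1$, hence over $\mathcal Q$. So the claim for $(a,w)$ follows from the claim for $(a',uw)$.
\end{proof}

\subsection{The local entailment}

\begin{theorem}\label{local}
Let $\pi$ be a smooth representation of $G(\Q_p)$, injective over $K$ if $G$ has type $E_8$. Let $\Lambda$ be a commutative $\F$-algebra acting on $\pi$ by endomorphisms. Suppose that $\Ext^i_K(\kappa,\pi)=0$ for $i=0,1$ and all $\kappa\in\Sigma(\lambda)$. Then
\[
\length_\Lambda\Hom_K(F(\lambda_\J),\pi)\ \ge\ \length_\Lambda\Hom_K(F(\lambda),\pi).
\]
\end{theorem}
\begin{proof}
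Put $V=\pi_L^{L_1}$ and $\lambda^{(j)}=\lambda+\delta_{J_1}+\dots+\delta_{J_j}$. A direct limit of copies of a module $N$ has length at most that of $N$. So by Lemmas \ref{injective} and \ref{ordinary}, it suffices to construct $\Lambda$-linear injections
\begin{equation}\label{step}
\Hom_{L(\F_p)}(F_L(\lambda^{(j-1)}),V)\hookrightarrow\Hom_{L(\F_p)}(F_L(\lambda^{(j)}),V),\qquad 1\le j\le k.
\end{equation}

The derived group of $L$ is $\mathrm{SL}_4^k$, and its center $Z$ is a split torus. The fundamental coweights of $L$ lift to cocharacters of $T$. They extend the inclusion of $\mathrm{SL}_4^k$ to a surjection $\GL_4^k\times Z\to L$, whose kernel is a central split torus. Write its source as $\GL_4\times L'$, singling out the $j$th factor. The two weights in \eqref{step} pull back to $F(\lambda_0)\boxtimes\tau'$ and $F(\lambda_5)\boxtimes\tau'$, with $\lambda_0,\lambda_5$ as in \S\ref{sec3} and with the same weight $\tau'$ of $L'$.

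Consider the smooth representation $\pi'=\Hom_{L'(\Z_p)}(\tau',\pi_L)$ of $\GL_4(\Q_p)$. Theorem \ref{GL4} for $\pi'$ gives \eqref{step}, once we check its hypothesis. Let $\kappa$ be a constituent of $R_{\GL_4}(1,0)$ which does not cover $F(\lambda_0)$. It has the same central character as $F(\lambda_0)$, so $\kappa\boxtimes\tau'$ descends to a weight $F_L(\mu)$. For $i\le1$ we have an embedding
\[
\Ext^i_{\GL_4(\F_p)}(\kappa,\pi'^{K_1})\hookrightarrow\Ext^i_{(\GL_4\times L')(\F_p)}(\kappa\boxtimes\tau',V)=\Ext^i_{L(\F_p)}(F_L(\mu),V).
\]
By Lemma \ref{ordinary}, it is enough to prove that $\mu$ is regular and $F(\mu)\in\Sigma(\lambda)$.

Use the base point $\xi=\lambda^{(j)}-(p-1)\eta$, which lies in $W_L\hat\lambda+p\Z\Phi_L$. For $w$ in the Weyl group of $J_j$ and bounded $\nu\in\Z J_j$, the representation $R_L(w,\nu)$ pulls back to the tensor product of $R_{\GL_4}(w,\nu)$ with the principal series of $L'$ whose cosocle is $\tau'$. By (Q2) and Lemma \ref{pattern},
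\begin{equation}\label{levi}
[R_G(w,\nu):F(\lambda)]=[R_L(w,\nu):F_L(\lambda)] .
\end{equation}

Both $F_L(\mu)$ and $F_L(\lambda)$ occur in $R_L(1,0)$. So $\mu$ is congruent modulo $p-1$ to a bounded translate of a conjugate of $\xi$, and it is regular. Since $F(\mu)$ is a quotient of $\Ind F_L(\mu)$, and similarly for $\lambda$, both $F(\mu)$ and $F(\lambda)$ occur in $R_G(1,0)$.

Finally, choose $(w,\nu)$ such that $R_{\GL_4}(w,\nu)$ contains $\kappa$ but not $F(\lambda_0)$. Here $\nu$ lies in the root lattice, because $\kappa$ also occurs in $R_{\GL_4}(1,0)$. Then $R_G(w,\nu)$ contains $F(\mu)$, and by \eqref{levi} it does not contain $F(\lambda)$. Thus $F(\mu)\in\Sigma(\lambda)$.
\end{proof}

\section{Entailments of Serre weights}\label{sec5}

\subsection{Weak entailments for all eigensystems}
Let $\mathbf G/E$ and $v$ be as in Theorem \ref{thmA}. Fix a maximal compact subgroup $K_\infty$ at infinity and a level $K^v$ away from $v$ such that $K^vK$ is neat. For open $K'\subseteq K$ put
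\[
Y_{K'}=\mathbf G(E)\backslash\mathbf G(\mathbb A_E)/K_\infty K^vK' .
\]
Let $\m$ be a maximal ideal of a commutative $\F$-algebra of Hecke operators away from $v$. We define
\[
W(\m)=\{\kappa:H^*(Y_K,\kappa^\vee)_\m\ne0\}.
\]

\begin{theorem}\label{arithmetic}
Let $\lambda$ be generic and $\J$ a non-empty small family. In type $E_8$ assume that $\mathbf G(E\otimes\mathbb R)$ is compact. Suppose that $W(\m)$ is non-empty and disjoint from $\Sigma(\lambda)$. Let $i_0$ be minimal such that $H^{i_0}(Y_K,\kappa^\vee)_\m\neq0$ for some $\kappa$. Then
\[
\dim H^{i_0}(Y_K,F(\lambda_\J)^\vee)_\m\ \ge\ \dim H^{i_0}(Y_K,F(\lambda)^\vee)_\m .
\]
In particular, there is no $\m$ with $W(\m)=\{F(\lambda)\}$.
\end{theorem}
\begin{proof}
The spaces $\widetilde H^j=\varinjlim_{K'}H^j(Y_{K'},\F)_\m$ are smooth representations of $G(\Q_p)$. There is a Hochschild--Serre spectral sequence
\[
\Ext^i_K(\kappa,\widetilde H^j)\Longrightarrow H^{i+j}(Y_K,\kappa^\vee)_\m .
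\]
Every non-zero smooth representation contains a Serre weight, so $i_0$ is the least $j$ with $\widetilde H^j\ne0$. Put $\pi=\widetilde H^{i_0}$. Then
\[
\Hom_K(\kappa,\pi)=H^{i_0}(Y_K,\kappa^\vee)_\m,\qquad\Ext^1_K(\kappa,\pi)\subseteq H^{i_0+1}(Y_K,\kappa^\vee)_\m .
\]
If $\mathbf G$ is compact at infinity, then $Y_K$ is finite and $\pi$ is injective over $K$. So Theorem \ref{local} applies with $\Lambda=\F$, and gives the inequality. If $W(\m)=\{F(\lambda)\}$, its left side would be zero and its right side would not.
\end{proof}

\subsection{Entailments for unitary groups}\label{patched}
Let $G=\GL_n$, and let $\F$ be the residue field of a sufficiently large $p$-adic integer ring $\mathcal O$. For a generic tame inertial type $\tau$, let $\mathrm{JH}(\tau)$ be the set of constituents of the reduction of the associated Deligne--Lusztig representation. Let $\mathcal X^{\eta,\tau}$ be the potentially crystalline substack of the Emerton--Gee stack of $\Q_p$ \cite{EG}, and let $\mathcal C_\sigma$ be the component of the reduced stack labelled by $\sigma$. With the normalizations of \cite{LLHLM}, Theorem 7.4.2 of that paper gives
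\begin{equation}\label{components}
\mathcal X^{\eta,\tau}_{\mathrm{red}}=\bigcup_{\sigma\in\mathrm{JH}(\tau)}\mathcal C_\sigma .
\end{equation}
This result only needs $\tau$ to be deep in its alcove.

Let $\overline\rho:G_{\Q_p}\to\GL_n(\F)$ have framed deformation ring $R^\square$. Through the versal morphism we regard $\mathcal X^{\eta,\tau}_{\mathrm{red}}$ and $\mathcal C_\sigma$ as defining closed subsets of $\Spec R^\square$.

\begin{defn}
Let $R_\infty$ be a flat, complete, local Noetherian $R^\square$-algebra. A \emph{patched module} is a finitely generated $R_\infty[[K]]$-module $M_\infty$ with the following properties.
\begin{enumerate}
\item It is projective as a pseudocompact $\mathcal O[[K]]$-module, and the action of $K$ extends to an $R_\infty$-linear action of $\GL_n(\Q_p)$.
\item For generic $\tau$ and $\kappa\in\mathrm{JH}(\tau)$, the support of $M_\infty(\kappa)=(M_\infty\otimes\kappa)_K$ is a union of irreducible components of the preimage of $\mathcal X^{\eta,\tau}_{\mathrm{red}}$ in $\Spec R_\infty$.
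\end{enumerate}
\end{defn}

Let $\overline r$ be automorphic on a definite unitary group which is $\GL_n(\Q_p)$ at $v$, with local component $\overline\rho$ there. Under the Taylor--Wiles hypotheses, the main one being that $\overline r$ has adequate image after adjoining $\zeta_p$, the construction of \cite[\S\S2, 4]{CEG} gives a patched module; see also \cite[Appendix A]{LLHLM}. It satisfies $M_\infty(\kappa)\ne0$ if and only if $\overline r$ is modular of weight $\kappa$, for the chosen level and coefficients away from $v$. The existence of this module is all that we use from those hypotheses. So Theorem \ref{thmB} is part (2) of the following.

\begin{theorem}\label{unitary}
Let $M_\infty$ be a patched module, $\lambda$ a generic weight, and $\J$ a small family.
\begin{enumerate}
\item If $\pp$ is a generic point of the preimage of $\mathcal C_{F(\lambda)}$ in $\Spec R_\infty$, then
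\[
\length M_\infty(F(\lambda_\J))_\pp\ \ge\ \length M_\infty(F(\lambda))_\pp .
\]
\item If $\lambda$ is in the lowest alcove, then $\supp M_\infty(F(\lambda))\subseteq\supp M_\infty(F(\lambda_\J))$. In particular, $M_\infty(F(\lambda))\ne0$ implies $M_\infty(F(\lambda_\J))\neq0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\pp$ be a generic point of the preimage of a component $\mathcal C_\sigma$. By flatness it lies over the generic point of $\mathcal C_\sigma$. So by \eqref{components} it lies over $\mathcal X^{\eta,\tau}_{\mathrm{red}}$ only if $\sigma\in\mathrm{JH}(\tau)$. Hence, for generic $\kappa$,
\begin{equation}\label{elimination}
M_\infty(\kappa)_\pp\ne0\implies\kappa\text{ covers }\sigma .
\end{equation}

For (1), let $\mathcal I$ be the injective hull of $R_\infty/\pp$, and put
\[
\pi=\varinjlim_{K'}\Hom_{R_\infty}\big((M_\infty\otimes_{\mathcal O}\F)_{K'},\mathcal I\big).
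\]
This is a smooth representation of $\GL_n(\Q_p)$ with a commuting action of $\Lambda=(R_\infty\otimes_{\mathcal O}\F)_\pp$. For a finite-dimensional smooth representation $V$ of $K$ we have $\Hom_K(V,\pi)=\Hom_{R_\infty}(M_\infty(V),\mathcal I)$. This is exact in $V$, so $\pi$ is injective over $K$. Its length over $\Lambda$ is the length of $M_\infty(V)_\pp$. By \eqref{elimination} it vanishes for $V\in\Sigma(\lambda)$. So (1) follows from Theorem \ref{local}.

For (2), let $\pp$ be a generic point of the support of $M_\infty(F(\lambda))$. By the definition of a patched module and \eqref{components}, it is a generic point of the preimage of some $\mathcal C_\sigma$. By \eqref{elimination}, $F(\lambda)$ covers $\sigma$. Lemma \ref{covering}(2) gives $\sigma=F(\lambda)$, and then (1) shows that $M_\infty(F(\lambda_\J))_\pp\ne0$.
\end{proof}

The diagram $A_{n-1}$ contains $\lfloor n/4\rfloor$ mutually orthogonal subdiagrams of type $A_3$. Their non-empty subfamilies give the $2^{\lfloor n/4\rfloor}-1$ weights of Theorem \ref{thmB}.

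\end{document}
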